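\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Kc}{\mathcal K}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Small-time global controllability to trajectories for non-homogeneous incompressible Navier--Stokes equations with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the density dependent incompressible Navier--Stokes equations in a smooth bounded domain of dimension two or three. The velocity and the inflow density are controlled on a small part of the boundary, and the no-slip condition holds on the remaining wall. We prove global exact controllability to smooth trajectories, in any positive time, when the controlled part meets each component of the boundary and the densities equal the same constant near the wall. Neither smallness of the data nor a geometric condition on the target flow is required. Without the two assumptions, we prove global approximate controllability in any positive time. The proofs use a very light fluid, which is injected by moving sources and transmits the action of the control to the whole domain.
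\end{abstract}

\noindent{\bf AMS subject classifications.} 35Q30, 76D55, 93B05, 93C20.

\section{Introduction}

This article deals with the controllability, for large data and in short time, of a viscous incompressible fluid of variable density which adheres to a wall.

\medskip
{\bf Setting and main results.}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a smooth bounded domain. Let $\Gamma_c$ be a non-empty open subset of $\partial\Omega$, and call $\Gamma_0=\partial\Omega\setminus\Gamma_c$ the wall. Given $T>0$, $\nu>0$ and a smooth force field $g$ on $[0,T]\times\R^d$ (for instance zero, or gravity), we consider
\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
\partial_t\sigma+\dv(\sigma y)&=&0&\text{in }(0,T)\times\Omega,\\
\sigma(\partial_ty+y\cdot\nabla y)-\nu\Delta y+\nabla p&=&\sigma g&\text{in }(0,T)\times\Omega,\\
\dv y&=&0&\text{in }(0,T)\times\Omega,\\
y&=&0&\text{on }(0,T)\times\Gamma_0.
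\end{array}\right.
\end{equation}
A \emph{controlled trajectory} is a solution of \eqref{NS} such that
\[
\sigma\in L^\infty((0,T)\times\Omega)\cap C([0,T];L^2(\Omega)),\quad \inf\sigma>0,\quad
y\in H^1(0,T;L^2(\Omega))\cap L^2(0,T;H^2(\Omega)).
\]
As in \cite{BEG}, the controls are the velocity on $\Gamma_c$ and the density of the fluid entering through $\Gamma_c$. We denote by $\Vc(\Omega)$ the space of smooth divergence free fields with compact support in $\Omega$, and by $V^0(\Omega)$ and $V^1(\Omega)$ its closures in $L^2$ and $H^1$.

\begin{theorem}\label{Thm-Exact}
Let $T>0$ and assume that $\Gamma_c$ meets every connected component of $\partial\Omega$. Let $(\ov\sigma,\ov y)$ be a solution of \eqref{NS}, smooth on $[0,T]\times\ov\Omega$, with $\ov\sigma>0$ and $\ov y=0$ on $\partial\Omega$. Let $y_0\in V^1(\Omega)$ and $\sigma_0\in L^\infty(\Omega)$ with $\inf\sigma_0>0$. Assume that, for some constant $\sigma_w$,
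\begin{equation}\label{Wall}
\sigma_0=\ov\sigma(t,\cdot)=\sigma_w\quad\text{in a fixed neighborhood of }\Gamma_0,\qquad t\in[0,T].
\end{equation}
Then there is a controlled trajectory such that
\[
(\sigma,y)(0)=(\sigma_0,y_0),\qquad(\sigma,y)(T)=(\ov\sigma,\ov y)(T).
\]
\end{theorem}

Some condition at the wall has to be expected. A Lipschitz flow does not move the points of $\Gamma_0$, so it cannot change a continuous density there. For approximate controllability, both \eqref{Wall} and the assumption on $\Gamma_c$ can be dropped.

\begin{theorem}\label{Thm-Approx}
Let $T>0$ and let $\Gamma_c$ be any non-empty open subset of $\partial\Omega$. Let $\sigma_0,\sigma_1\in L^\infty(\Omega)$ have positive lower bounds, and let $y_0\in V^1(\Omega)$, $y_1\in V^0(\Omega)$. For every $\eta>0$ there is a controlled trajectory starting from $(\sigma_0,y_0)$ such that
\[
\|y(T)-y_1\|_{L^2(\Omega)}\le\eta,\qquad\big|\{x\in\Omega:\ \sigma(T,x)\ne\sigma_1(x)\}\big|\le\eta .
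\]
\end{theorem}

{\bf Strategy of the proof.}
We enlarge $\Omega$ through $\Gamma_c$ by an open set $\omega$, in which no equation has to be satisfied. Suppose that a connected region $\Dc(t)$ meeting $\omega$ is filled with a fluid of very small density $\eps$. Inertia is negligible there, so the velocity nearly solves the stationary Stokes system. By a Runge type argument, any force and any source of volume supported in $\Dc(t)$ can then be produced from $\omega$, up to a small error. The correction of the velocity needed for this is large, but it is supported in $\Dc(t)$ and does not act on the surrounding fluid.

The light fluid must therefore be brought everywhere in a short time. We use about $\ell^{-d}$ sources of radius $a\ll\ell$, which leave $\omega$ and take position on a grid of mesh $\ell$. Each source repels the ambient fluid, and thus remains inside the light region. Forces exerted at the sources approximate a distributed force, and this lets the fluid follow a prescribed reference flow. Later the sources become sinks and return to $\omega$.

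For exact controllability no light fluid may be left behind. We construct the reference flow so that every particle on which a force is needed passes several times through $\omega$, where its density can be changed. At time $T/2$ this gives any prescribed density exactly, and the velocity approximately. On $(T/2,T)$ we correct the velocity by a Carleman estimate and solve the transport equation backward from $\ov\sigma(T)$. This determines the density to be delivered at time $T/2$, and one fixed point argument couples the two time intervals.

\medskip
{\bf Related references and comments.}
Control problems for variable density flows are discussed in \cite{FC}. The closest result is due to Badra, Ervedoza and Guerrero \cite{BEG}. They prove local exact controllability to trajectories whose flow carries every particle out of $\ov\Omega$ before time $T$, the uncontrolled boundary being a strict outflow boundary. They also suggest that the return method might remove the first condition in some cases. Theorem \ref{Thm-Exact} is global, and its targets carry no particle out of $\ov\Omega$. Local stabilization in a channel is proved in \cite{Mitra}.

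Global controllability with a no-slip wall is the question raised by J.-L. Lions \cite{Lions} for homogeneous fluids, and Theorem \ref{Thm-Approx} answers its analogue for \eqref{NS}. In the homogeneous case, the return method \cite{Coron,Glass} gives global results when there is no wall \cite{CF,FI99} or under Navier conditions \cite{CMS}. No-slip walls are treated in \cite{CMSZ,LSZ}, in particular geometries and with an additional small distributed force. We use the inflow density in an essential way. Even when $\sigma_0=\ov\sigma=1$, our trajectories have a variable density at intermediate times, so we make no claim about the constant density system. We do not estimate the cost of the controls, and we do not know the optimal form of \eqref{Wall}.

Several ideas come from earlier work. Runge approximation for the Stokes system was applied to control by Glass and Horsin \cite{GH}. Gluing a forward and a backward density along the flow comes from \cite{EGGP,BEG}, and the weighted control estimate of Section \ref{Sec-Exact} is that of \cite{BEG}. In dimension three, the radius of our sources is close to the critical size in the homogenization of the Stokes system \cite{Allaire}. The estimates that are uniform near vacuum follow the method of \cite{CK,DM}.

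\medskip
{\bf Outline.}
Section \ref{Sec-Density} states the main intermediate result, Theorem \ref{Thm-Stage}, and constructs the sources and the density. Section \ref{Sec-Velocity} constructs the velocity and proves that theorem. Section \ref{Sec-Proofs} deduces Theorems \ref{Thm-Exact} and \ref{Thm-Approx}. The reference flow and the linear estimates are treated in the appendices.

\section{Controlling the density}\label{Sec-Density}

\subsection{Statement of the result}

After a scaling we may assume $\nu=1$ and $\sigma_w=1$. We push $\partial\Omega$ outward along its normal by a small smooth non-negative height, not identically zero and supported in $\Gamma_c$. This gives a smooth bounded domain $\Oc\supset\Omega$ with $\Gamma_0\subset\partial\Oc$. Set $\omega=\Oc\setminus\ov\Omega$, and fix concentric balls $B_k=B(x_*,k\varrho)$ with $\ov{B_{12}}\subset\omega$.

Function spaces now refer to $\Oc$, and $L^2H^1$ stands for $L^2(0,T;H^1(\Oc))$, etc. If $\mathsf A$ is the Stokes operator of $\Oc$, we write $|w|_*=\|\mathsf A^{3/8}w\|_{L^2}$. Thus $|w|_*\le\|w\|_{L^2}^{1/4}\|\nabla w\|_{L^2}^{3/4}$ on $V^1$.

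Given $0<\sigma_*\le1\le\sigma^*$ and a compact set $K\subset\Oc$, let $\Sigma$ be the set of measurable functions $\Oc\to[\sigma_*,\sigma^*]$ equal to $1$ outside $K$, with the topology of $L^2$.

\begin{theorem}\label{Thm-Stage}
Assume that each component of $\partial\Oc$ contains a point outside $\ov\Omega$. Let $T,\eta>0$, $\sigma_0\in\Sigma$, $y_0\in V^1$, and let $\Ac$ be a compact subset of a finite dimensional subspace of $\Vc$. There exist a non-empty compact convex metrizable subset $\Cc$ of a locally convex space, a continuous map $\Phi:\Cc\times\Sigma\times\Ac\to\Cc$, and a weakly continuous map $E:\Cc\to V^1$ with $|E|_*\le\eta$, such that the following holds. Whenever $\Phi(c,\sigma_1,\alpha)=c$, there is a controlled trajectory with
\[
(\sigma,y)(0)=(\sigma_0,y_0),\qquad(\sigma,y)(T)=(\sigma_1,\alpha+E(c))\qquad\text{in }\Omega .
\]
\end{theorem}

By the Schauder--Tychonoff theorem, such a point $c$ exists for each $(\sigma_1,\alpha)$. We keep $\Phi$ in the statement because $(\sigma_1,\alpha)$ will itself be an unknown in Section \ref{Sec-Exact}.

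For the proof we enlarge $K$ so that it contains $\ov{B_4}$, the supports of the elements of $\Ac$, and a neighborhood of $\supp(\sigma_0-1)$.

\subsection{A reference flow and a linear problem}\label{Sec-Ref}

Set $t_k=kT/5$ and $I_k=(t_k,t_{k+1})$. For a field $U$ vanishing on $\partial\Oc$, we denote by $\ov X(t,b)$ its trajectory passing through $b$ at time $t_1$, and by $Y(t,\cdot)$ the inverse of $\ov X(t,\cdot)$. We call $Y(t,x)$ the \emph{label} of $x$ at time $t$. The next result is proved in Appendix \ref{App-Ref}.

\begin{proposition}\label{Prop-Ref}
There exist $U\in C([0,T];V^1)\cap L^2H^2\cap L^1W^{1,\infty}$ and $P$, both smooth on $(0,T]\times\ov\Oc$, a compact set $K_0$ and a connected open set $G$ with $K_0\subset G\Subset\Oc$, such that:
\begin{enumerate}
\item[(i)] $U(0)=y_0$, $|U(T)|_*\le\eta/2$ and $\int_0^T\|U\|_{L^\infty(B_{12})}\le\varrho$;
\item[(ii)] for all $t$, the set $\ov X(t,K_0)$ contains $K$ and the support of $\partial_tU+U\cdot\nabla U-\Delta U+\nabla P-g$;
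\item[(iii)] for all $b\in\ov G$ and $k\in\{1,2,3\}$, there is $t\in I_k$ with $\ov X(t,b)\in\omega$.
\end{enumerate}
\end{proposition}

Fix a smooth function $\theta_1\ge0$ supported in $(t_4,T]$, with $\theta_1(T)=1$ and $\|\alpha\|_{L^\infty}\int\theta_1\le\varrho$ for all $\alpha\in\Ac$. The flow to be followed is
\[
W=U+\theta_1(t)\alpha .
\]
Choose a connected open set $G_1$ with $K_0\subset G_1\Subset G$. By (iii) and compactness, there is a non-negative $\varsigma\in C_c^\infty(\omega)$ with $\int_{I_k}\varsigma(\ov X(t,b))\,dt\ge2$ for $b\in\ov G$ and $k=1,2,3$. Fix $\mu>0$ so small that the closed $\mu$-neighborhoods of $K_0$ and $G_1$ lie in $G_1$ and $G$ respectively, and that
\begin{equation}\label{Visit}
\int_{I_k}\varsigma(\ov X(t,b(t)))\,dt\ge1\quad\text{if $b(\cdot)$ stays within distance $\mu$ of a point of }\ov G .
\end{equation}
Fix $\mu_0\in(0,1)$ with $\sqrt T\mu_0\le\varrho$ and $\sqrt T\mu_0\|\nabla Y\|_{L^\infty}\le\mu/4$.

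The deviation from $W$ will be estimated through the linear problem
\begin{equation}\label{Lin}
(\sigma+\vartheta)\partial_tw+\sigma(u\cdot\nabla w+w\cdot\nabla W)-\Delta w+\nabla p=H,\qquad w(t)\in V^1,\qquad w(0)=w_0,
\end{equation}
in which $\sigma$ may be very small. We set
\[
N_0(H)=\|H\|_{L^2H^{-1}},\quad N_1(H)=\|H\|_{L^2L^2}+\|\partial_tH\|_{L^1H^{-1}},\quad N_2(H)=\|H\|_{L^\infty L^2}+\|\partial_tH\|_{L^2H^{-1}} .
\]

\begin{lemma}\label{Lem-Lin}
There is $c_0=c_0(\Oc,\sigma^*)>0$ with the following property. Let $0\le\vartheta(x)\le1$, $0<\inf\sigma\le\sigma\le\sigma^*$, and $u=u_1+v\in L^2L^\infty\cap L^2H^1_0$. Assume that $m=\partial_t\sigma+\dv(\sigma u)$ is bounded and that
\[
|m|\le C_0\sqrt\sigma+m_1,\qquad\|m_1\|_{L^\infty L^{3/2}}+\|v\|_{L^\infty L^3}\le c_0 .
\]
If $w_0\in V^1$ and $N_1(H)<\infty$, then \eqref{Lin} has a unique solution in $H^1L^2\cap L^2H^2$, and
\begin{align}
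\|\sqrt{\sigma+\vartheta}\,w\|_{L^\infty L^2}+\|w\|_{L^2H^1}&\le C(\|w_0\|_{L^2}+N_0(H)),\label{E0}\\
\|\sqrt{\sigma+\vartheta}\,\partial_tw\|_{L^2L^2}+\|w\|_{L^\infty H^1}+\|w\|_{L^2H^2}&\le C(\|w_0\|_{H^1}+N_1(H)).\label{E1}
\end{align}
Here $C$ depends only on $\Oc$ and on bounds for $T$, $\sigma^*$, $C_0$, $\|u_1\|_{L^2L^\infty}$ and $\|\nabla W\|_{L^1L^\infty\cap L^2L^3}$, which are assumed finite. If moreover $w_0\in H^2$ and $\sigma(0)+\vartheta\ge\sigma_*$, then
\begin{equation}\label{E2}
\|w\|_{L^\infty H^2}+\|\partial_tw\|_{L^2H^1}\le C(\|w_0\|_{H^2}+N_2(H)),
\end{equation}
where $C$ depends in addition on $\sigma_*$, on $\|W\|_{C^2}$ and on a bound for
\begin{equation}\label{Coef}
\|u\|_{L^\infty L^6}+\big\||u|(|\nabla u|+m_1)\big\|_{L^\infty L^{3/2}}+\|\partial_tu\|_{L^2L^{3/2}} .
\end{equation}
\end{lemma}

The proof is in Appendix \ref{App-Lin}. No constant depends on $\inf\sigma$. Until the end of Section \ref{Sec-Velocity} we take $\vartheta=1_{B_{12}}$.

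\medskip
{\bf Choice of the initial time.}
For a short time, the uncontrolled no-slip problem in $\Oc$ has a solution $(\sigma^\flat,y^\flat)$ with data $(\sigma_0,y_0)$ and $y^\flat\in H^1L^2\cap L^2H^2$, see \cite{Simon}. For small $\tau$, the density $\sigma^\flat(\tau)$ equals $1$ outside $K$, since $y^\flat\in L^1L^\infty$. The field $w_0=y^\flat(\tau)-U(\tau)$ belongs to $H^2$ for almost every $\tau$, and it tends to $0$ in $V^1$ as $\tau\to0$. The constant in \eqref{E1} on $(\tau,T)$ is uniform in $\tau$, and its proof does not involve $C_0$. We can therefore fix $\tau<t_1$ such that $w_0\in H^2$ and the solution $w^0$ of \eqref{Lin} on $(\tau,T)$ with $H=0$ satisfies
\begin{equation}\label{w0}
\|w^0\|_{L^2L^\infty}\le\mu_0/3,\qquad|w^0(T)|_*\le\eta/6,\qquad\text{whenever }\|u_1-W\|_{L^2L^\infty}\le1 .
\end{equation}
We follow $(\sigma^\flat,y^\flat)$ until time $\tau$. From now on we take $\tau$ as the origin of time, and keep the notation $T$, $t_k$, $\sigma_0$, $y_0$. Thus $U$ and $P$ are smooth on $[0,T]\times\ov\Oc$, and $y_0=U(0)+w_0$.

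\medskip
{\bf The set $\Cc$.}
A fluid of density $\sigma$ follows $W$ if it is subjected to the force
\begin{equation}\label{DefF}
F=\sigma(\partial_tW+W\cdot\nabla W-g)-\Delta W+\nabla P .
\end{equation}
Let $F^\delta$ be the mollification in $(t,x)$, at scale $\delta$, of the extension of $F$ by zero. There are constants $C_k'$ such that $\|F^\delta\|_{C^k}\le C_k'\delta^{-k}$ whenever $0\le\sigma\le\sigma^*$ and $\alpha\in\Ac$.

We define $\Cc$ as the set of pairs $c=(\widehat w,\widehat F)$ such that $\widehat F\in C^\infty([0,T]\times\ov\Oc)$ satisfies these bounds, and $\widehat w\in H^1(0,T;V^1)\cap L^2W^{2,4}$ satisfies
\begin{gather}
\|\widehat w\|_{L^2L^\infty}\le\mu_0,\qquad|\widehat w(T)|_*\le\eta/2,\label{Ca}\\
\|\widehat w\|_{L^\infty H^1}+\|\partial_t\widehat w\|_{L^2L^2}\le A,\qquad\|\widehat w\|_{L^\infty L^\infty}\le M,\label{Cb}\\
\|\widehat w\|_{H^1H^1}+\|\widehat w\|_{L^2W^{2,4}}\le M_\ell .\label{Cd}
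\end{gather}
With the weak topology for $\widehat w$ and the $C^\infty$ topology for $\widehat F$, this set is compact, convex and metrizable. We put $E(c)=U(T)+\widehat w(T)$. The parameters of the construction are chosen in the order
\[
A,\quad\delta,\quad M,\quad q,\quad\delta',\quad\ell,\quad M_\ell,\quad\eps .
\]
The symbol $o(1)$ refers to $\ell\to0$, and $x\lesssim x'$ means $x\le C|\log\ell|^Cx'$. Both may depend on the parameters preceding $\ell$. Both are uniform in $(c,\sigma_1,\alpha)$, $M_\ell$ and $\eps$.

\subsection{The moving sources}\label{Sec-Sources}

{\bf Positions.}
Choose non-negative functions $\zeta_1,\dots,\zeta_J\in C_c^\infty(G_1)$ whose sum is at most $1$ and equals $1$ on the $\mu$-neighborhood of $K_0$. Set $\zeta(t,x)=\sum_j\zeta_j(Y(t,x))$. We take the supports so small that, for each $j$:
\begin{itemize}
\item there is an interval $[\tau_j,\tau_j']\subset I_2$, $\tau_j<\tau_j'$, during which $\ov X(t,\supp\zeta_j)\subset\omega$;
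\item the set $\supp\zeta_j$ can be translated within $G_1$ into $Y(0,B_1)$, and also into $Y(T,B_1)$, along polygonal lines parallel to the coordinate axes.
\end{itemize}
This is possible by Proposition \ref{Prop-Ref}, since $G_1$ is connected and contains $Y(0,B_1)$ and $Y(T,B_1)$. For small $\ell$, we may round the vertices of these lines to $\ell\mathbb Z^d$, so that they run along the edges of this lattice.

Let $2\delta<\min\{t_1,T-t_4\}$. We parametrize the lines by smooth functions $\pi_j:[0,T]\to\R^d$, with derivatives bounded independently of $\ell$, such that
\[
\pi_j=0\ \text{ on }[\delta,T-\delta],\qquad\supp\zeta_j+\pi_j(t)\subset Y(t,B_1)\ \text{ for }t\in\{0,T\}.
\]
We move the groups one after the other, so that at each time at most one $\pi_j(t)$ is outside $\ell\mathbb Z^d$. The sources are indexed by the pairs $i=(j,b)$ with $b\in\supp\zeta_j\cap\ell\big(\mathbb Z^d+\frac jJ(1,\dots,1)\big)$, and are located at
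\[
x_i(t)=\ov X(t,b+\pi_j(t)).
\]
The labels of two distinct sources always differ by at least $\ell/J$ in one coordinate. Hence the points $x_i(t)$ are separated by a fixed multiple of $\ell$. They stay in a fixed compact subset of $\Oc$.

\medskip
{\bf Strengths.}
Fix $q\ge M+\sup|W|+\sup|x_i'|+1$, independently of $\ell$ and $\alpha$. For a small $\delta'\in(0,\delta)$, to be fixed in the proof of Lemma \ref{Lem-Flow}, take smooth functions $q_j:[0,T]\to[-q,q]$ vanishing near $0$ and $T$, with
\[
q_j=q\ \text{ on }[\delta',\tau_j],\qquad q_j=-q\ \text{ on }[\tau_j',T-\delta'] .
\]
The radius of the sources is
\[
a=\ell^3|\log\ell|\quad\text{if }d=3,\qquad a=\ell^9\quad\text{if }d=2 .
\]
Let $\phi_a=a^{-d}\phi(\cdot/a)$ be a radial mollifier supported in $B(0,a)$, and let $\phi_*\in C_c^\infty(B_1)$ have integral $1$. Let $\theta_\delta(t)\in[0,1]$ be a smooth cut-off supported in $[\delta,T-\delta]$, equal to $1$ on $[2\delta,T-2\delta]$, with $\int|\theta_\delta'|=2$. The force exerted at the sources is
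\[
f(t,x)=\theta_\delta(t)\sum_{i=(j,b)}\ell^d\zeta_j(b)\,\widehat F(t,x_i(t))\,\phi_a(x-x_i(t)).
\]
For each $t$ we define smooth fields $v_f$ and $v_s$, vanishing on $\partial\Oc$, by the stationary Stokes problems
\begin{equation}\label{Defv}
\begin{aligned}
-\Delta v_f+\nabla p_f&=f-\theta_\delta\zeta\widehat F,&\dv v_f&=0,\\
-\Delta v_s+\nabla p_s&=0,&\dv v_s&=|\mathbb S^{d-1}|\,a^{d-1}\sum_{i=(j,b)}q_j(t)\big(\phi_a(x-x_i(t))-\phi_*(x)\big).
\end{aligned}
\end{equation}
Their sum $v=v_f+v_s$ vanishes near $t=0$ and $t=T$.

To estimate these fields, let $D$ denote any first derivative in $(t,x)$, and set
\[
r(t,x)=\min\Big\{\ell,\ a+\min_i|x-x_i(t)|\Big\},\qquad\Lambda_f=\ell^dr^{1-d},\qquad\Lambda_s=a^{d-1}r^{-d},
\]
\[
n_f=\ell,\quad n_f'=1,\qquad n_s=a^{d-1}\ell^{-d},\quad n_s'=a^{d-2}\ell^{-d}.
\]
The choice of $a$ ensures that, for $\iota\in\{f,s\}$,
\begin{equation}\label{Scales}
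\Lambda_\iota\le1/r,\qquad n_\iota'\ge1,\qquad n_\iota(n_\iota')^3\lesssim\ell .
\end{equation}
We use the Kato norm $\|h\|_\Kc=\sup_x\int_\Oc|h(x')|\,k(x-x')\,dx'$, where $k(x)=|x|^{-1}$ if $d=3$ and $k(x)=1+|\log|x||$ if $d=2$. It dominates the $L^1$ norm. The Schur test, applied to $|h|^{1/2}(-\Delta)^{-1}|h|^{1/2}$, gives the first of the following inequalities, and the second follows by Cauchy--Schwarz:
\begin{equation}\label{Kato}
\int_\Oc|h|\,z^2\le C\|h\|_\Kc\|\nabla z\|_{L^2}^2\quad(z\in H^1_0),\qquad\|h\|_{H^{-1}}\le C\|h\|_\Kc .
\end{equation}

\begin{lemma}\label{Lem-v}
Uniformly in $t$, and for $\iota\in\{f,s\}$,
\begin{equation}\label{Estv}
|v_\iota|+|Dv_\iota|\lesssim\Lambda_\iota,\qquad|D^2v_\iota|\lesssim\Lambda_\iota/r,\qquad\|\Lambda_\iota\|_\Kc\lesssim n_\iota,\qquad\|\Lambda_\iota/r\|_\Kc\lesssim n_\iota' .
\end{equation}
Moreover $\|v_f\|_{L^\infty}=o(1)$, and $|v_s|\le Cq+o(1)$ with $C$ depending only on $\phi$. One has $v_s=o(1)$ outside the balls $B(x_i,\sqrt{a\ell})$, and
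\begin{equation}\label{Sphere}
v_s=q_j(t)\frac{x-x_i}{a}+o(1)\quad\text{for }|x-x_i|=a .
\end{equation}
Finally, $\|v\|_{L^\infty L^6}+\|Dv\|_{L^\infty L^{3/2}}=o(1)$.
\end{lemma}

\begin{proof}
The field $v_s$ is the sum of the terms $q_ja^{d-1}S_a(x,x_i)$, where $S_a(x,x')$ is the mollification in $x'$ of $(x-x')/|x-x'|^d$ plus a smooth function. The derivatives of order $n$ of $S_a$ are bounded by $C(a+|x-x'|)^{1-d-n}$. Since the sources are separated, all of them except the nearest one contribute in total at most $Ca^{d-1}\ell^{-d}$, $Ca^{d-1}\ell^{-d}|\log\ell|$ and $Ca^{d-1}\ell^{-d-1}$, for $n=0,1,2$ respectively. By Newton's theorem, mollification does not change $(x-x')/|x-x'|^d$ when $|x-x'|\ge a$. All the pointwise claims on $v_s$ follow.

Let $\mathsf G(x,x')$ be the Green tensor of the Stokes system. For $x'$ in a compact subset of $\Oc$, it is the whole space tensor plus a smooth function. Let $\mathsf G_a$ be its mollification in $x'$, and set $c_j(t,b)=\theta_\delta\zeta_j(b)\widehat F(t,\ov X(t,b))$. As $\ov X(t,\cdot)$ preserves volume, $v_f$ is a sum of quadrature errors:
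\[
v_f(t,x)=\sum_j\Big(\ell^d\sum_b\mathsf G_a(x,\ov X(t,b))\,c_j(t,b)-\int\mathsf G(x,\ov X(t,b))\,c_j(t,b)\,db\Big).
\]
Apply $n\in\{0,1\}$ derivatives. The boundedly many lattice cells within distance $C\ell$ of $Y(t,x)$ contribute at most $C\ell^dr^{2-d-n}$, with an additional factor $|\log\ell|$ if $d=2$ and $n=0$. A cell at a distance $d'\ge C\ell$ contributes at most $C\ell^{d+1}(d')^{1-d-n}$, and these terms add up to $O(\ell|\log\ell|)$. This gives $|v_f|+|Dv_f|\lesssim\Lambda_f$. It also gives $v_f=o(1)$, because $\ell^3/a\to0$ when $d=3$. For two derivatives, we bound the discrete sum term by term by $C(\ell^dr^{-d}+|\log\ell|)$. The integral solves a Stokes problem with smooth data, and is bounded in $C^2$.

For the Kato norms, we integrate separately over each ball $B(x_i,\ell)$ and over their complement. This yields $\|r^{1-d}\|_\Kc\lesssim\ell^{1-d}$ and $\|r^{-d}\|_\Kc\lesssim a^{2-d}+\ell^{-d}\lesssim\ell^{-d}$. Together with $r\ge a$, this proves \eqref{Estv}.

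Lastly, $v$ is bounded and tends to $0$ in $L^1$. Since $\Lambda_\iota^2\le\Lambda_\iota/r$, we also have $\int\Lambda_\iota^{3/2}\lesssim(n_\iota n_\iota')^{1/2}\lesssim\ell^{1/2}$.
\end{proof}

\subsection{Properties of the flow}

Set
\[
u=W+v+\widehat w .
\]
This field vanishes on $\partial\Oc$ and belongs to $L^2(0,T;C^1(\ov\Oc))$. Let $X(t,t',x)$ be its trajectory passing through $x$ at time $t'$. The region through which the control will be transmitted is
\[
\Dc(t)=\omega\cup\Dc_+(t)\cup\Dc_-(t),
\]
where $\Dc_+(t)=X(t,0,B_3)$ for $t<t_3$, $\Dc_-(t)=X(t,T,B_3)$ for $t>t_2$, and these two sets are empty at the other times.

\begin{lemma}\label{Lem-Flow}
If $\delta'$ and then $\ell$ are small enough, the following hold.
\begin{enumerate}
\item[(i)] For $t'\in\{0,T\}$ and all $t$,
\[
|X(t,t',B_4)\setminus B_{12}|+|X(t,t',K)\setminus\{\zeta(t,\cdot)=1\}|\lesssim n_s .
\]
\item[(ii)] Every component of $\Dc(t)$ meets $\omega$, and $\ov B(x_i(t),a)\subset\Dc(t)$ for all $i$ and $t$.
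\item[(iii)] Along any trajectory $x(t)$ of $u$, the label moves by at most $\mu$ during $[t_1,t_4]$. If the label belongs to $K_0$ at some time in $[0,T]$, then $\int_{I_k}\varsigma(x(t))\,dt\ge1$ for $k=1,2,3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We take $t'=0$, the other case being symmetric. Let $h(t,x)$ be Lipschitz, with $h(0,\cdot)=0$ on a set $S$ and
\[
|(\partial_t+(u-v_s)\cdot\nabla)h|\le\gamma(t),\qquad\int_0^T\gamma\le1 .
\]
Then $\widetilde h=\min\{1,(h-\int_0^t\gamma)_+\}$ satisfies $(\partial_t+(u-v_s)\cdot\nabla)\widetilde h\le0$. Therefore
\[
\frac d{dt}\int_{X(t,0,S)}\widetilde h\le\|\nabla h\|_{L^\infty}\|v_s\|_{L^1}+\|\dv v_s\|_{L^1}\lesssim n_s ,
\]
so that $|X(t,0,S)\cap\{h\ge2\}|\lesssim n_s$. We apply this twice:
\[
S=B_4,\quad h=\min\Big\{2,\frac{(|x-x_*|-4\varrho)_+}{4\varrho}\Big\};\qquad\qquad S=K,\quad h=\frac2\mu\dist(Y(t,x),K_0).
\]
In the first case, each of $U$, $\theta_1\alpha$, $\widehat w$, $v_f$ has norm at most $\varrho$ in $L^1(0,T;L^\infty(B_{12}))$. In the second case $(\partial_t+W\cdot\nabla)h=0$ almost everywhere, because $\alpha$ is supported in $\{h=0\}$, and the choice of $\mu_0$ gives $\int\gamma\le1/2+o(1)$.

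(ii) The sets $X(t,0,B_3)$ and $X(t,T,B_3)$ are connected, and their measure is $|B_3|+o(1)$. By (i) they meet $B_{12}\subset\omega$.

Since $|u|+|x_i'|\le Cq$, we can fix $\delta'$ so that particles and sources move by less than $\varrho/2$ during a time $\delta'$. For $t\le\delta'$, the ball $\ov B(x_i(t),a)$ is then contained in $B_2\subset\omega\cap X(t,0,B_3)$. For $t\in[\delta',\tau_j]$, formula \eqref{Sphere} and the choice of $q$ give
\[
(u-x_i')\cdot(x-x_i)>0\quad\text{on }|x-x_i|=a .
\]
No particle can therefore enter the ball during this interval, and the ball remains in $X(t,0,B_3)$. For $t\in[\tau_j,\tau_j']$ the ball lies in $\omega$. For $t\ge\tau_j'$, the same argument with time reversed shows that it lies in $X(t,T,B_3)$.

(iii) The label $b(t)=Y(t,x(t))$ solves $b'=\nabla Y\,(\theta_1\alpha+v+\widehat w)$. When $b\notin G_1$, we have $\alpha=0$ and $v=o(1)$ at $x(t)$. Hence $\dist(b(t),G_1)$ varies by at most $\mu/4+o(1)$ on $[0,T]$.

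On $[t_1,t_4]$ we have $\theta_1=0$ and the labels of the sources are fixed. In label coordinates, $v=o(1)$ outside fixed balls of radius $C\sqrt{a\ell}=o(\ell)$ whose centers are $\ell/J$-separated. The part of the path $b$ lying outside these balls has length at most $\mu/4+o(1)$. The path thus meets $O(1/\ell)$ balls, and their diameters add up to $o(1)$. Its diameter is at most $\mu/4+o(1)$, which is the first claim. If $b(t)\in K_0$ at some time, then $b(t_1)\in G$ by the previous paragraph, and \eqref{Visit} applies.
\end{proof}

\subsection{Construction of the controlled density}

Let $\Theta:\R\to[0,1]$ be smooth, with $\Theta(0)=0$ and $\Theta=1$ on $[1,\infty)$. Let $\chi\in C_c^\infty(B_4;[0,1])$ equal $1$ on $B_3$. The functions
\[
\beta_k(t,x)=\Theta\Big(\int_{I_k\cap(0,t)}\varsigma(X(t',t,x))\,dt'\Big),\qquad k\in\{1,3\},
\]
record the visits of a particle to $\omega$. Write $X_0=X(0,t,x)$ and $X_T=X(T,t,x)$. For $0<\eps<\sigma_*$ we define
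\begin{equation}\label{DefSigma}
\begin{gathered}
\kappa=\big(1-(1-\beta_3)\chi(X_0)\big)\big(1-\beta_1\chi(X_T)\big),\\
\sigma=\eps(1-\kappa^2)+\kappa^2\big((1-\beta_1)\sigma_0(X_0)+\beta_1\sigma_1(X_T)\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{Lem-Density}
The function $\sigma$ takes its values in $[\eps,\sigma^*]$ and has the following properties.
\begin{enumerate}
\item[(i)] The function $m=\partial_t\sigma+\dv(\sigma u)$ equals $\sigma\dv v_s$ in $\Omega$. In $\Oc$ it satisfies $|m|\le C_0\sqrt\sigma+\sigma^*|\dv v_s|$, where $C_0$ depends only on $\varsigma,\Theta,\sigma_*,\sigma^*$.
\item[(ii)] $\sigma=\eps$ in $\Dc(t)\cap\Omega$.
\item[(iii)] $\sigma(0)=\sigma_0$ and $\sigma(T)=\sigma_1$ outside $B_4$.
\item[(iv)] For each $t$, the function $(1-\zeta)F$ vanishes outside a set of measure $\lesssim n_s$. Moreover, for $z\in H_0^1$,
\begin{equation}\label{Nondeg}
\|z\|_{L^2}\le\sigma_*^{-1/2}\|\sqrt{\sigma+\vartheta}\,z\|_{L^2}+\epsilon_\ell\|\nabla z\|_{L^2},\qquad\epsilon_\ell\lesssim n_s^{1/3}.
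\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Along a trajectory only $\beta_1$ and $\beta_3$ vary. They do so at a bounded rate, and only in $\omega$. The derivative of $\sigma$ along the flow is thus supported in $\omega$ and bounded by $C\kappa\le C_0\sqrt\sigma$. This is (i).

A particle which is in $K$ at time $0$ or $T$ has its label in $K_0$ at that time. By Lemma \ref{Lem-Flow}(iii), it has $\beta_1=1$ for $t\ge t_2$ and $\beta_3=1$ for $t\ge t_4$. Also, $\beta_3=0$ for $t\le t_3$. Hence $\kappa=0$ on $\Dc_\pm(t)$, which is (ii). For the same reason $\kappa(T,x)=1$ if $x\notin B_4$. If $\beta_1(T,x)<1$, then neither $x$ nor $X(0,T,x)$ is in $K$, so $\sigma_0(X(0,T,x))=\sigma_1(x)=1$. This proves (iii) at time $T$. At time $0$ it is immediate.

Outside $\ov X(t,K_0)$, Proposition \ref{Prop-Ref}(ii) gives $F=(\sigma-1)(\partial_tU+U\cdot\nabla U-g)$. We have $\sigma=1$ outside $X(t,0,K)\cup X(t,T,K)$. We also have $\sigma+\vartheta\ge\sigma_*$ outside $(X(t,0,B_4)\cup X(t,T,B_4))\setminus B_{12}$. Thus (iv) follows from Lemma \ref{Lem-Flow}(i) and the embedding $H_0^1\subset L^6$.
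\end{proof}

\section{Controlling the velocity}\label{Sec-Velocity}

\subsection{Removing the forces and the sources}

The force $f$ and the divergence of $v_s$ are not admissible in $\Omega$. We cancel them by a field supported in $\Dc(t)$. Note that $f$, $v_s$ and $\Dc(t)$ depend only on $(c,\alpha)$, and not on $\sigma_1$ or $\eps$.

\begin{lemma}\label{Lem-Runge}
Let $\ell$ and $M_\ell$ be fixed, and let $\eta'>0$. There are continuous maps $(c,\alpha)\mapsto R,Q,e$ from $\Cc\times\Ac$ to $C^2([0,T]\times\ov\Oc)$ such that $\supp R(t)\subset\Dc(t)$, $R(0)=R(T)=0$, $\|e\|_{C^1([0,T];H^1_0)}\le\eta'$, and
\begin{equation}\label{Runge}
\dv(v_s+R)=0,\qquad f-\Delta R+\nabla Q=e\qquad\text{in }(0,T)\times\Omega .
\end{equation}
\end{lemma}

\begin{proof}
{\it A density property.} Let $D_0\Subset\Oc$ be a smooth connected open set meeting $\omega$. We claim that
\[
\mathcal N=\{\Delta R-\nabla Q+h:\ R\in\Vc(D_0),\ Q\in C_c^\infty(D_0),\ h\in C_c^\infty(D_0\cap\omega)^d\}
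\]
is dense in $H^1_0(D_0)^d$. A distribution $z$ annihilating $\mathcal N$ satisfies $\dv z=0$, and $\Delta z$ is a gradient by de Rham's theorem. Hence $\Delta^2z=0$ and $z$ is analytic. It vanishes in $D_0\cap\omega$, so $z=0$.

{\it Localization.} By linearity we may treat one source at a time. Let $f_i$ be its term in $f$, and let $s_i=|\mathbb S^{d-1}|a^{d-1}q_j\phi_a(\cdot-x_i)$. By Lemma \ref{Lem-Flow}(ii), for each $(t,c,\alpha)$ there is a set $D_0$ as above with
\[
\ov B(x_i(t),a)\subset D_0\Subset\Dc(t).
\]
Convergence in $\Cc$ implies strong convergence of $\widehat w$ in $L^2(0,T;C^1(\ov\Oc))$, by the Aubin--Lions lemma, and hence uniform convergence of the flows. The same $D_0$ is therefore suitable in a neighborhood of $(t,c,\alpha)$. We cover the compact set $[0,T]\times\Cc\times\Ac$ by finitely many such neighborhoods. We fix a subordinate partition of unity, made of products of smooth functions of $t$ and continuous functions of $(c,\alpha)$. It does not depend on $x$, so it suffices to construct $R,Q,e$ on one neighborhood, with $e$ arbitrarily small.

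{\it Construction.} Take $\phi_0\in C_c^\infty(D_0\cap\omega)$ of integral $1$. Let $\mathcal B$ be the Bogovskii operator of $D_0$. It is a right inverse of the divergence on functions of mean zero, bounded from $H_0^n$ to $H_0^{n+1}$ for all $n$, see \cite[Section III.3]{Galdi}. Put
\[
R_0=-\mathcal B\Big(s_i-\phi_0\int s_i\Big),\qquad z=f_i-\Delta R_0 .
\]
The fields $z$ and $\partial_tz$ stay in a bounded subset of $H_0^2(D_0)$, hence in a compact subset of $H_0^1(D_0)$. There is thus an orthogonal projection $\Pi$ of $H^1_0(D_0)^d$ onto a finite dimensional subspace of $\mathcal N$ for which $e=z-\Pi z$ and $\partial_te$ are uniformly as small as we wish. Using a basis of this subspace, we write $\Pi z=\Delta R_1-\nabla Q+h$, with $(R_1,Q,h)$ linear in $z$. Then $R=R_0+R_1$, extended by zero, satisfies $\dv R=-s_i$ and $f_i-\Delta R+\nabla Q=e$ outside $\omega$. All these fields are smooth, depend continuously on the parameters, and vanish when $f_i$ and $s_i$ do.
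\end{proof}

\subsection{Proof of Theorem \ref{Thm-Stage}}

{\bf Definition of $\Phi$.}
Given $(c,\sigma_1,\alpha)$, we have defined $u$, $\sigma$, $F$, $R$ and $e$. We set $\Phi(c,\sigma_1,\alpha)=(w,F^\delta)$, where $w$ solves \eqref{Lin} with $H=H_1+H_2+H_f+H_s+H_R$ and
\begin{align*}
H_1&=\theta_\delta\zeta F^\delta-\zeta F,\qquad H_2=-(1-\zeta)F,\\
H_\iota&=-\sigma(\partial_tv_\iota+u\cdot\nabla v_\iota+v_\iota\cdot\nabla W),\qquad\iota\in\{f,s\},\\
H_R&=-e-\eps(\partial_tR+u\cdot\nabla R+R\cdot\nabla u+R\cdot\nabla R).
\end{align*}
For small $\ell$, Lemma \ref{Lem-Lin} applies with $u_1=W+\widehat w$ and $m_1=\sigma^*|\dv v_s|$. By \eqref{Ca}, the constants in \eqref{E0} and \eqref{E1} are independent of all the parameters $A,\dots,\eps$. Since $u$ is bounded independently of $\ell$, the last assertion of Lemma \ref{Lem-v} bounds \eqref{Coef} by $C(A)+o(1)$. The constant in \eqref{E2} thus depends only on $A$.

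\medskip
{\bf Estimates on the source terms.}
For a field $z$ we have
\begin{equation}\label{DtSigma}
\partial_t(\sigma z)=\sigma(\partial_tz+u\cdot\nabla z)+mz-\sum_n\partial_n(\sigma u_nz).
\end{equation}
For small $\ell$, the norms $\|u\|_{L^2L^2}$ and $\|m\|_{L^\infty L^{3/2}}$ are bounded independently of all the parameters. So are, therefore, $\|F\|_{L^\infty L^\infty}$ and $\|\partial_tF\|_{L^2H^{-1}}$. For small $\delta$, the usual estimates on mollifiers give $N_0(\theta_\delta\zeta(F^\delta-F))\le C\delta$. We deduce
\begin{equation}\label{H1}
N_0(H_1)\le C\delta^{1/2},\qquad N_1(H_1)\le C,\qquad N_2(H_1)\le C(\delta).
\end{equation}
Similarly $N_2(H_2)\le C$, while $N_0(H_2)=o(1)$ by Lemma \ref{Lem-Density}(iv).

Next write $H_\iota=-\sigma z$. We have $|Du|+|m|\lesssim1/r+|D\widehat w|$, so Lemma \ref{Lem-v} gives
\[
|z|\lesssim\Lambda_\iota,\qquad|\partial_tz|+|u||\nabla z|+|m||z|\lesssim\Lambda_\iota/r+\Lambda_\iota|D\widehat w| .
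\]
Since $\Lambda_\iota^2\le\Lambda_\iota/r$, estimate \eqref{Kato} yields
\[
\|\Lambda_\iota\|_{L^2}\lesssim(n_\iota')^{1/2},\qquad\big\|\Lambda_\iota|D\widehat w|\big\|_{H^{-1}}\lesssim(n_\iota')^{1/2}\|D\widehat w\|_{L^2}.
\]
The $H^{-1}$ norm of a function is at most that of any pointwise majorant of its modulus. Using \eqref{DtSigma} and \eqref{Cb}, we obtain
\[
N_0(H_\iota)\lesssim n_\iota,\qquad N_2(H_\iota)\lesssim n_\iota' .
\]

Finally, once $\ell$ and $M_\ell$ are fixed, we choose $\eta'$ in Lemma \ref{Lem-Runge}, and then $\eps$, so small that
\begin{equation}\label{HR}
N_2(H_R)+\|H_R\|_{L^2L^4}\le\ell .
\end{equation}
This is possible because $R$ is bounded in $C^2$ on $\Cc\times\Ac$ and does not depend on $\eps$. By \eqref{Scales}, we have shown that
\begin{equation}\label{Small}
N_0(H')\,(1+N_2(H'))^3=o(1),\quad N_2(H')\lesssim n_s',\qquad H'\in\{H_2,H_f,H_s,H_R\}.
\end{equation}

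{\bf The set $\Cc$ is invariant.}
Split $w=w^0+w^1+w^2$. Here $w^0$ carries the initial datum, $w^1$ the source $H_1$, and $w^2$ the four other sources.

Let $w'$ be the solution with zero initial datum and source $H'$, for one of these four sources. Estimates \eqref{E0} and \eqref{E2} give
\[
\|w'\|_{L^\infty H^1}^2\le2\|w'\|_{L^2H^1}\|\partial_tw'\|_{L^2H^1}\le CN_0(H')N_2(H').
\]
Agmon's inequality $\|z\|_{L^\infty}^2\le C\|z\|_{H^1}\|z\|_{H^2}$ then gives $\|w'\|_{L^\infty L^\infty}^4\le CN_0(H')N_2(H')^3$. Testing the equation with $\partial_tw'$ and using that $u$ is bounded, we also get
\[
\|\sqrt{\sigma+\vartheta}\,\partial_tw'\|_{L^2L^2}^2\le CN_0(H')N_2(H')+CN_0(H')^2 .
\]
Hence, by \eqref{Small},
\begin{equation}\label{w2}
\|w^2\|_{L^\infty H^1}+\|w^2\|_{L^\infty L^\infty}+\|\sqrt{\sigma+\vartheta}\,\partial_tw^2\|_{L^2L^2}=o(1).
\end{equation}
We can now fix the parameters.

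\emph{Choice of $A$.} By \eqref{E2} we have $\|\partial_tw\|_{L^2H^1}\lesssim n_s'$, and $\epsilon_\ell n_s'\lesssim\ell^{1/3}$ by \eqref{Scales}. Thus \eqref{Nondeg}, \eqref{E1}, \eqref{H1} and \eqref{w2} give $\|w\|_{L^\infty H^1}+\|\partial_tw\|_{L^2L^2}\le C+o(1)$, with $C$ independent of all the parameters. We take $A=C+1$.

\emph{Choice of $\delta$.} Interpolating between \eqref{E0} and \eqref{E1}, and using \eqref{Nondeg} at time $T$, we get
\[
\|w^1\|_{L^2L^\infty}\le C\delta^{1/4},\qquad|w^1(T)|_*\le C\delta^{1/8}+o(1).
\]
We fix $\delta$ with $C\delta^{1/4}\le\mu_0/3$ and $C\delta^{1/8}\le\eta/6$. By \eqref{w0} and \eqref{w2}, $w$ satisfies \eqref{Ca} for small $\ell$.

\emph{Choice of $M$.} By \eqref{E2} and \eqref{H1}, $\|w^0+w^1\|_{L^\infty L^\infty}\le C(A,\delta)$. This bound does not involve $q$. We take $M=C(A,\delta)+1$. We then fix $q$ and $\delta'$ as in Section \ref{Sec-Density}, and $\ell$ so small that all the preceding estimates hold. Then $w$ satisfies \eqref{Cb}.

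\emph{Choice of $M_\ell$.} By \eqref{Cb} and \eqref{HR}, the norms $N_2(H)$ and $\|H\|_{L^2L^4}$ are bounded independently of $M_\ell$ and $\eps$. Estimate \eqref{E2} and the $W^{2,4}$ estimate for the stationary Stokes system then bound $w$ in $H^1H^1\cap L^2W^{2,4}$. We take this bound as $M_\ell$, and finally choose $\eps$ according to \eqref{HR}. Thus $\Phi$ takes its values in $\Cc$.

\medskip
{\bf Continuity.}
Let $(c,\sigma_1,\alpha)$ run through a convergent sequence. The fields $u$ converge in $L^2(0,T;C^1(\ov\Oc))$ and the flows converge uniformly. Their Jacobians are bounded above and below, since $\dv u=\dv v_s$ is fixed. Approximating $\sigma_0$ and the limit of the $\sigma_1$ by continuous functions, we see that the densities \eqref{DefSigma} converge in $L^2L^2$. They are also uniformly bounded. Hence $F^\delta$ converges in $C^\infty$, and we may pass to the limit in \eqref{Lin} along any weakly convergent subsequence of solutions. By uniqueness, the whole sequence converges.

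\medskip
{\bf Fixed points.}
Assume that $w=\widehat w$ and $F^\delta=\widehat F$. Adding \eqref{DefF}, \eqref{Defv} and \eqref{Lin}, we find a pressure $p'$ such that
\[
\sigma(\partial_tu+u\cdot\nabla u-g)-\Delta u+\nabla p'=f+H_R\quad\text{in }(0,T)\times\Omega .
\]
Set $y=u+R$. In $\Omega$ we have $\sigma=\eps$ on the support of $R$, by Lemma \ref{Lem-Density}(ii). Therefore \eqref{Runge} gives $\dv y=0$ and
\[
\sigma(\partial_ty+y\cdot\nabla y-g)-\Delta y+\nabla(p'+Q)=f-e-\Delta R+\nabla Q=0\quad\text{in }(0,T)\times\Omega .
\]
In $\Omega$ we also have $\sigma=\eps$ on the support of $\dv v_s$. Hence
\[
\partial_t\sigma+\dv(\sigma y)=\sigma\dv v_s+\eps\dv R=0\quad\text{in }(0,T)\times\Omega .
\]
Finally, $y=0$ on $\partial\Oc\supset\Gamma_0$, $y(0)=y_0$ and $y(T)=\alpha+E(c)$. Together with Lemma \ref{Lem-Density}(iii), this proves Theorem \ref{Thm-Stage}. \qed

\section{Proofs of Theorems \ref{Thm-Exact} and \ref{Thm-Approx}}\label{Sec-Proofs}

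\subsection{Proof of Theorem \ref{Thm-Exact}}\label{Sec-Exact}

We choose the height defining $\Oc$ to be positive somewhere on each component of $\partial\Omega$, and positive at all boundary points outside the open neighborhood in \eqref{Wall}. We extend $\sigma_0$ by $1$, and $y_0$ and $\ov y$ by $0$. Thus $\ov y$ is Lipschitz and divergence free in $\Oc$. We extend $\ov\sigma$ to a smooth positive function equal to $1$ near $\partial\Oc$. The function $\sigma_0$ also equals $1$ near $\partial\Oc$.

\medskip
{\bf A weighted control estimate.}
Let $\psi_0$ be smooth on $\ov\Oc$, positive in $\Oc$ and zero on $\partial\Oc$, with all its critical points in $B_1$, see \cite{FI96}. Set
\[
\widetilde\psi(t,x)=c_1\big(\psi_0(x)+(1+\|\ov y\cdot\nabla\psi_0\|_{L^\infty})(T-t)\big),
\]
where $c_1>0$ is so small that $\widetilde\psi\le1$. At each time, $\widetilde\psi$ is constant and minimal on $\partial\Oc$ and has no critical point outside $B_1$. It is therefore admissible in \cite[Section 2.1]{BEG}. With the parameter $m$ of that paper equal to $5$, the corresponding weights are
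\[
\xi=\theta(t)e^{\lambda(\widetilde\psi+30)},\qquad\varphi=\theta(t)\lambda e^{36\lambda}-\xi,\qquad\varphi^*(t)=\max_{\ov\Oc}\varphi(t,\cdot),\qquad\aleph=\xi^{-2}e^{s\varphi}.
\]
Here $\theta\ge1$ is the time weight of that paper, with its parameter $T_0$ at most $T/2$. On $[T/2,T)$ it is non-decreasing and independent of $s$, and it equals $(T-t)^{-5}$ near $T$. We fix $\lambda$ large and write
\[
\|z\|_{Z}=\|\aleph z\|_{L^2L^2}+\|e^{3s\varphi^*/4}z\|_{L^2H^2\cap H^1L^2}.
\]
We use the following consequence of \cite[Theorem 2.2]{BEG}, applied with zero initial datum and with any smooth extension of $\ov y$. The journal version of that paper covers $d\in\{2,3\}$.

\begin{proposition}[\cite{BEG}]\label{Prop-BEG}
There is $C$ such that, for all large $s$, there is a linear map $\mathcal S$ with the following property. If $\aleph f\in L^2L^2$, then $z=\mathcal Sf$ takes its values in $V^1$, vanishes at $t=0$ and $t=T$, satisfies $\|z\|_Z\le C\|\aleph f\|_{L^2L^2}$, and solves, for some $p$,
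\[
\ov\sigma(\partial_tz+\ov y\cdot\nabla z+z\cdot\nabla\ov y)-\Delta z+\nabla p=f\quad\text{in }(0,T)\times\Omega .
\]
\end{proposition}

Only the restriction of $z$ to $(T/2,T)$ will be part of the trajectory. Fix a smooth function $\beta(t)\in[0,1]$ with $\beta(T/2)=1$ and $\beta=0$ near $T$. On $(T/2,T)$ we look for
\[
y=\ov y+u,\qquad u=z+\beta w,\qquad\sigma=\ov\sigma+\rho,
\]
where $z$ and $w$ take their values in $V^1$, $w$ is defined on $(T/2,T)$, and
\begin{equation}\label{Balls}
\|z\|_Z\le r,\qquad\|w\|_{L^2L^\infty}\le r^2,\qquad\|w\|_{L^2H^2\cap H^1L^2}\le A' .
\end{equation}
The constants $s$, $r$ and $A'$ are chosen in this order.

\medskip
{\bf The density.}
Given $(z,w)$, let $\rho$ solve $\partial_t\rho+(\ov y+u)\cdot\nabla\rho=-u\cdot\nabla\ov\sigma$ on $(T/2,T)$, with $\rho(T)=0$. If $X$ is the measure preserving flow of $\ov y+u$ given by \cite{DL}, then
\[
\rho(t,x)=\int_t^T(u\cdot\nabla\ov\sigma)(t',X(t',t,x))\,dt' .
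\]
We have $(\partial_t+\ov y\cdot\nabla)\widetilde\psi\le-c_1$ and $\theta'\ge0$. Hence $(\partial_t+\ov y\cdot\nabla)\log\aleph\ge c_1s$ for large $s$. Moreover $\int_{T/2}^T\|u\cdot\nabla\log\aleph\|_{L^\infty}\le C_sr\le1$ if $r$ is small. It follows that $\aleph(t,x)\le e^{1-c_1s(t'-t)}\aleph(t',X(t',t,x))$ for $t'\ge t$. Since $\varphi^*$ is non-decreasing, we obtain on $(T/2,T)$
\begin{equation}\label{EstRho}
\|\aleph\rho\|_{L^2L^2}\le\frac Cs\|\aleph u\|_{L^2L^2}\le\frac{Cr}s+C_sr^2,\qquad\|e^{3s\varphi^*/4}\rho\|_{L^\infty L^\infty}\le C_sr .
\end{equation}
Recall that $\ov y$ is Lipschitz and vanishes on $\partial\Oc$. For small $r$, the trajectories meeting $\supp\nabla\ov\sigma$ therefore stay in a fixed compact subset of $\Oc$. We can thus fix $K$, $\sigma_*$ and $\sigma^*$, independently of $(z,w)$ and $A'$, so that $\sigma_0$ and all the densities $\sigma(t)$ belong to $\Sigma$.

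\medskip
{\bf The new value of $z$.}
Set $z^{\rm new}=\mathcal Sf$, where $f$ vanishes outside $(T/2,T)\times\Omega$ and is given there by
\[
f=-\rho(\partial_t\ov y+\ov y\cdot\nabla\ov y-g)-\sigma\beta'w-\rho(\partial_tz+\ov y\cdot\nabla z+z\cdot\nabla\ov y)-\sigma u\cdot\nabla z .
\]
The first term is estimated by \eqref{EstRho}. The second is of size $r^2$ and vanishes near $T$. For the last two terms we use $\aleph\le e^{3s\varphi^*/2}$, estimate \eqref{EstRho}, and the bounds $C_sr$ for $e^{3s\varphi^*/4}u$ in $L^2L^\infty$ and for $e^{3s\varphi^*/4}\nabla z$ in $L^\infty L^2$. The time derivative of the weight only produces powers of $\theta$, which are absorbed by $\aleph e^{-3s\varphi^*/2}\le e^{-s\varphi^*/2}$. Thus
\[
\|z^{\rm new}\|_Z\le Cr/s+C_sr^2 .
\]
We fix $s$ large and then $r$ small, so that $\|z^{\rm new}\|_Z\le r$, $\|u\|_{L^2L^\infty}\le1$ and $\|z(T/2)\|_{V^1}\le1$.

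\medskip
{\bf The first half of the time interval.}
Let $\eta>0$, and choose $y_1\in\Vc$ with $|y_1-\ov y(T/2)|_*\le\eta$. The embedding $V^1\subset D(\mathsf A^{3/8})$ is compact and $\Vc$ is dense in $V^1$. There is therefore an orthogonal projection $\Pi$ of $V^1$ onto a finite dimensional subspace of $\Vc$ such that $|z'-\Pi z'|_*\le\eta\|z'\|_{V^1}$ for all $z'\in V^1$. We apply Theorem \ref{Thm-Stage} on $(0,T/2)$ with $\Ac=\{y_1+\Pi z':\|z'\|_{V^1}\le1\}$. For $c\in\Cc$ we set
\[
\alpha=y_1+\Pi z(T/2),\qquad c^{\rm new}=\Phi(c,\sigma(T/2),\alpha).
\]

{\bf The new value of $w$.}
The mismatch at time $T/2$ is
\[
w_*=\alpha+E(c)-\ov y(T/2)-z(T/2).
\]
It satisfies $|w_*|_*\le3\eta$, and it is bounded in $V^1$ independently of $A'$. Let $w^{\rm new}$, with values in $V^1$, solve
\[
\sigma\big(\partial_tw^{\rm new}+(\ov y+u)\cdot\nabla w^{\rm new}+w^{\rm new}\cdot\nabla\ov y\big)-\Delta w^{\rm new}+\nabla p=0,\qquad w^{\rm new}(T/2)=w_* .
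\]
Here $\sigma\ge\sigma_*$, and $\partial_t\sigma+\dv(\sigma(\ov y+u))=\partial_t\ov\sigma+\ov y\cdot\nabla\ov\sigma$ is bounded. By \eqref{E0} and \eqref{E1}, the solution operator is uniformly bounded from $V^0$ to $L^2H^1$ and from $V^1$ to $L^2H^2$. By interpolation,
\[
\|w^{\rm new}\|_{L^2L^\infty}\le C\|w^{\rm new}\|_{L^2H^{7/4}}\le C|w_*|_*\le3C\eta ,
\]
with $C$ independent of $\eta$. We fix $\eta$ with $3C\eta\le r^2$, and then take for $A'$ the bound given by \eqref{E1}.

\medskip
{\bf Conclusion.}
The map $(c,z,w)\mapsto(c^{\rm new},z^{\rm new},w^{\rm new})$ preserves the product of $\Cc$ with the set \eqref{Balls}. With the weak topologies for $z$ and $w$, this product is compact, convex and metrizable.

The map is continuous. Indeed, along a convergent sequence, $u$ converges strongly in $L^2H^1$. By the stability theorem of \cite{DL}, $\rho$ converges in $C([T/2,T];L^2)$. The sources $f$ converge as distributions and are bounded in the weighted space, so they converge weakly in it. The fields $\alpha$ converge because $\Pi$ has finite rank, and $w_*$ converges weakly in $V^1$. Finally, $w^{\rm new}$ converges weakly by uniqueness for its equation.

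The Schauder--Tychonoff theorem provides a fixed point. At this point, we add the equation of $z$ to $\beta$ times the equation of $w$. This shows that $(\ov\sigma+\rho,\ov y+u)$ solves \eqref{NS} on $(T/2,T)$. This solution equals $(\ov\sigma,\ov y)(T)$ at time $T$, and $(\sigma(T/2),\alpha+E(c))$ at time $T/2$. By Theorem \ref{Thm-Stage}, the latter state is reached from $(\sigma_0,y_0)$. Joining the two trajectories proves Theorem \ref{Thm-Exact}. \qed

\subsection{Proof of Theorem \ref{Thm-Approx}}

By density we may assume $y_1\in\Vc(\Omega)$. We extend the densities by $1$ and the velocities by $0$. We repeat Sections \ref{Sec-Density} and \ref{Sec-Velocity} with $\sigma_1$ fixed and $\Ac=\{y_1\}$. The light fluid no longer has to be removed, and three simplifications result.

\emph{The reference flow.} Let $K_0\subset\Oc$ be compact, with $|\Oc\setminus K_0|\le\eta/2$. We take $P=0$ and $U=U_0+Z$, where $U_0$ and $Z$ are built in Step 1 of Appendix \ref{App-Ref} for the compact set $K_0$. That step uses no assumption on $\Gamma_c$. Then Proposition \ref{Prop-Ref}(i) holds with $U(T)=0$, and we can choose $\varsigma$ and $\mu$ so that \eqref{Visit} holds with $K_0$ in place of $\ov G$. We fix $\mu_0$ and the initial time as before.

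\emph{The forces.} We take $G_1=\Oc$ and drop the condition involving $[\tau_j,\tau_j']$. We choose $\sum\zeta_j$ equal to $1$ outside a boundary layer of width $h$, with gradient bounded by $C/\dist(\cdot,\partial\Oc)$. By Hardy's inequality, multiplication by $\zeta$ is bounded on $H_0^1$ uniformly in $h$. The function $\partial_t\zeta=-U\cdot\nabla\zeta$ is also uniformly bounded. We merge $H_1$ and $H_2$ into $H_1=\theta_\delta\zeta F^\delta-F$. For $\delta$ small depending on $h$, estimate \eqref{H1} holds with $C(\delta+h)^{1/2}$ as its first bound. We fix $h$ at the same step as $\delta$.

\emph{The density.} We use no sinks, and take $q_j=q$ on $[\delta',T-\delta']$. Accordingly we set $\kappa=1-\chi(X_0)$ and $\Dc(t)=\omega\cup X(t,0,B_3)$ for all $t$.

The following statements keep their proofs: the bound on $X(t,0,B_4)\setminus B_{12}$ in Lemma \ref{Lem-Flow}(i), Lemma \ref{Lem-Flow}(ii), the first claim of Lemma \ref{Lem-Flow}(iii), Lemma \ref{Lem-Density}(i)--(ii), the identity $\sigma(0)=\sigma_0$ outside $B_4$, and \eqref{Nondeg}. Now that $H_2$ is absent, these are all that Section \ref{Sec-Velocity} needs to construct a trajectory. A fixed point of $\Phi$ thus gives a controlled trajectory starting from $(\sigma_0,y_0)$, with $y(T)=y_1+w(T)$ and $|w(T)|_*$ as small as we wish.

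Let $x\in\Omega$. If $X(t_1,T,x)\in K_0$, then $\beta_1(T,x)=1$. If in addition $x\notin X(T,0,B_4)$, then $\sigma(T,x)=\sigma_1(x)$. The flow changes the measure of any set by at most $\|\dv v_s\|_{L^1L^1}=o(1)$. The remaining points of $\Omega$ therefore form a set of measure at most $\eta/2+o(1)$. \qed

\appendix

\section{Proof of Proposition \ref{Prop-Ref}}\label{App-Ref}

Near $\partial\Oc$ we use coordinates $(x',s)\in\partial\Oc\times[0,s_1)$. Here $x'$ is the nearest boundary point, and $s$ is the integral, along the normal, of the Jacobian of the normal coordinates. The volume element is then $dx'\,ds$, and $\partial_s=\nabla s$ is the inward unit normal on $\partial\Oc$. We extend $s$ to a smooth function with $s\ge s_1$ outside this collar. We may assume that the collar does not meet $\ov{B_{12}}$.

\medskip
{\bf Step 1. The initial phase and the interior moves.}
Let $y^\sharp$ be the local strong solution of the homogeneous no-slip Navier--Stokes equations in $\Oc$, with force $g$ and datum $y_0$. It is smooth for $t>0$, and $\sqrt t\,y^\sharp\in L^2H^3$, see \cite{Temam}. By Agmon's inequality, $y^\sharp\in L^1W^{1,\infty}$. Set $U_0=\theta_0(t)y^\sharp$, where the cut-off $\theta_0$ equals $1$ near $0$ and is supported in $[0,t_1)$. If its support is short, $\|U_0\|_{L^1W^{1,\infty}}$ is as small as we wish.

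Join a point $x\in\ov\Omega\cap\Oc$ to $\omega$ by a smooth path $\gamma(t)$ in $\Oc\setminus\ov{B_{12}}$. Cutting off a stream function or a vector potential, we get a smooth field with values in $\Vc(\Oc\setminus\ov{B_{12}})$ which equals $\gamma'(t)$ near $\gamma(t)$. We follow this field by its time reversal. The resulting \emph{move} takes a neighborhood of $x$ into $\omega$, and then returns every point to its place.

Given a compact subset of $\Oc$, finitely many moves suffice for all its points outside $\omega$. We perform them one after the other in each of $I_1,I_2,I_3$, and call $Z$ the resulting field.

\medskip
{\bf Step 2. Moves along the wall.}
For each $x'\in\partial\Oc$ there is a smooth tangent field on $\partial\Oc$, with zero surface divergence, whose flow takes $x'$ to $\partial\Oc\setminus\ov\Omega$ in time at most $1$. If $d=2$, take a multiple of the unit tangent. If $d=3$, join $x'$ to that set by an embedded arc, and take a multiple of the rotated gradient of a function which vanishes on the arc with non-zero differential.

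By compactness there are finitely many such fields $b_n$, and $s_0\in(0,s_1/3)$, $c>0$, with the following property. Every point $(x',s)$ with $s\le2s_0$ is carried, at constant $s$ and in time at most $1$, to a distance at least $c$ from $\Omega$ by one of the $b_n$. We take $Z$ as in Step 1 for the compact set $\{s\ge s_0\}$.

Let $h>0$ be small, and set $m_h(s)=\phi_1(s)\phi_2(s/h)$. The cut-off $\phi_1$ equals $1$ on $[0,2s_0]$ and is supported in $[0,3s_0)$. The function $\phi_2$ is smooth and non-decreasing, equal to the identity on $[0,2]$ and constant on $[3,\infty)$. Thus $|m_h|+|sm_h'|\le C$. Let $\Psi_h(s)=h^3\Psi(s/h)$, where $\Psi$ is smooth, equals $s^3/6$ on $[0,2]$ and is supported in $[0,3)$. On $\partial\Oc$, write
\[
\Delta(sb_n)=k_n+k_n'\nabla s,\qquad k_n\text{ tangent}.
\]
In the coordinates $(x',s)$, we define the divergence free fields
\[
Z_n^h=m_h(s)\,b_n(x')+h^{-1}\big(-\Psi_h'(s)\,k_n(x')+\Psi_h(s)\,(\dv_{x'}k_n)\,\partial_s\big).
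\]
They vanish on $\partial\Oc$ and satisfy $|Z_n^h|+s|\nabla Z_n^h|\le C$. The second term is $O(h)$, and its $s$-component is $O(hs)$.

In $\{s\le2h\}$ we have $Z_n^h=h^{-1}\widetilde Z_n$, where $\widetilde Z_n$ is a fixed smooth field. It is $O(s)$ and its $s$-component is $O(s^3)$, so $\widetilde Z_n\cdot\nabla\widetilde Z_n=O(s^2)$. By the choice of $k_n$, we have $-\Delta\widetilde Z_n+\nabla(sk_n')=O(s)$. Now set
\[
U^h=U_0+Z+\sum_n\lambda_n'(t)Z_n^h .
\]
The smooth functions $\lambda_n$ go from $0$ to $8$ and back to $0$ once in each of $I_1,I_2,I_3$, and all the moves take place in disjoint time intervals. The above computations give a pressure $P^h$ such that
\[
\mathcal R^h=\partial_tU^h+U^h\cdot\nabla U^h-\Delta U^h+\nabla P^h-g
\]
vanishes on a fixed interval $(0,t_0)$, and is bounded in $\{s\le2h\}$ uniformly in $h$.

\medskip
{\bf Step 3. An exact solution near the wall.}
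Let $\phi_3$ be a cut-off equal to $1$ on $[0,1]$ and supported in $[0,2)$. We look for $\widetilde U$ with values in $V^1$, vanishing for $t\le t_0$, such that
\[
\partial_t\widetilde U-\Delta\widetilde U+\nabla\widetilde P+U^h\cdot\nabla\widetilde U+\widetilde U\cdot\nabla U^h+\widetilde U\cdot\nabla\widetilde U=-\phi_3(s/h)\mathcal R^h .
\]
The right-hand side is $O(h^{1/4})$ in $L^4L^4$. For $t\ge t_0$, Hardy's inequality gives
\[
\|U^h\cdot\nabla\widetilde U+\widetilde U\cdot\nabla U^h\|_{L^4}\le C\|\nabla\widetilde U\|_{L^4}
\]
uniformly in $h$. The Stokes system has maximal regularity from $L^4L^4$ to $W^{1,4}L^4\cap L^4W^{2,4}$, see \cite{GS}. By interpolation and Gronwall's lemma, the same holds for the linear part of our equation, uniformly in $h$. This space embeds into $C([0,T];W^{1,4})$, so the quadratic term is a bounded bilinear map into $L^4L^4$. For small $h$, the contraction principle gives a solution of size $O(h^{1/4})$ in $L^4(0,T;C^1(\ov\Oc))\cap C([0,T];V^1)$.

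Set $U=U^h+\widetilde U$ and $P=P^h+\widetilde P$. This is a strong solution of the homogeneous Navier--Stokes equations with the smooth force $g+(1-\phi_3(s/h))\mathcal R^h$. It is therefore smooth for $t>0$. Property (i) holds for small $h$, because all the moves vanish on $B_{12}$ and $U^h(T)=0$.

\medskip
{\bf Step 4. The trajectories.}
In $\{s\le h\}$, the trajectories of $U$ satisfy $|\dot s|\le\gamma(t)s$ with
\[
\gamma=C(\|\nabla U_0\|_{L^\infty}+\|\nabla\widetilde U\|_{L^\infty})+O(h).
\]
We may assume $\int\gamma\le\log2$. A trajectory on which $s\ge h'$ at some time, where $h'\le h$, then has $s\ge h'/2$ at all times. We take
\[
K_0=\{s\ge h/2\},\qquad G=\{s>h/4\}.
\]
For small $h$, the set $G$ is connected and $K\subset\{s\ge h\}$. Property (ii) follows. Moreover, $s\ge h/8$ on the trajectories with labels in $\ov G$.

It remains to prove (iii). Here $o(1)$ refers to $h\to0$. During a move along the wall, a trajectory in the collar satisfies
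\[
\frac d{dt}\log s=o(1),\qquad\frac{dx'}{dt}=\lambda_n'\,m_h(s)\,b_n(x')+o(1),
\]
where the errors are measured in $L^1$ in time. The function $m_h$ is uniformly Lipschitz in the variable $\log s$. Thus $m_h(s)$ stays within $o(1)$ of its value $\ov m$ at the start of the move. By Gronwall's lemma, $x'(t)$ stays within $o(1)$ of the flow of $b_n$ at time $\ov m\lambda_n(t)$. During an interior move, the trajectories stay within $o(1)$ of those of $Z$. Consequently, every particle starts each move within $o(1)$ of its label.

Consider a label in $\ov G$ with $s\le s_0$. For it $\ov m\ge1/8$, so $\ov m\lambda_n$ sweeps $[0,1]$, and the field $b_n$ associated with this label takes the particle into $\omega$. A label with $s\ge s_0$ either lies in $\omega$ or is taken into $\omega$ by an interior move. By compactness, this happens with a margin independent of $h$. Hence (iii) holds for small $h$. \qed

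\section{Proof of Lemma \ref{Lem-Lin}}\label{App-Lin}

We use Galerkin approximations built on the eigenfunctions of $\mathsf A$. Since $\partial_t\sigma=m-\dv(\sigma u)$, the mass matrix is absolutely continuous in time, and the computations below are justified at that level. We write $\|\cdot\|_p$ for the norm of $L^p(\Oc)$, $\widetilde\sigma=\sigma+\vartheta$ and $z=u\cdot\nabla w+w\cdot\nabla W$. Note that
\begin{equation}\label{mterm}
\int|m||w|^2\le C_0\|\sqrt\sigma w\|_2\|w\|_2+c_0\|w\|_6^2\le\tfrac14\|\nabla w\|_2^2+C\|\sqrt\sigma w\|_2^2
\end{equation}
for all $w\in H^1_0$, if $c_0$ is small.

\medskip
{\bf Proof of \eqref{E0}.}
Testing with $w$ gives
\[
\frac12\frac d{dt}\int\widetilde\sigma|w|^2+\|\nabla w\|_2^2=\frac12\int m|w|^2-\int\sigma(w\cdot\nabla W)\cdot w+\langle H,w\rangle .
\]
We conclude by \eqref{mterm} and Gronwall's lemma.

\medskip
{\bf Proof of \eqref{E1}.}
Testing with $\mathsf Aw$ gives
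\begin{equation}\label{Ell}
\|w\|_{H^2}\le C\big(\|\sqrt{\widetilde\sigma}\,\partial_tw\|_2+\|z\|_2+\|H\|_2\big).
\end{equation}
We also have $\|z\|_2\le\gamma(t)\|\nabla w\|_2+Cc_0\|w\|_{H^2}$, where $\gamma=\|u_1\|_\infty+C\|\nabla W\|_3$ belongs to $L^2(0,T)$. For small $c_0$ it follows that
\[
\|z\|_2\le2\gamma\|\nabla w\|_2+Cc_0\big(\|\sqrt{\widetilde\sigma}\,\partial_tw\|_2+\|H\|_2\big).
\]
Testing with $\partial_tw$, we then obtain
\[
\frac12\|\sqrt{\widetilde\sigma}\,\partial_tw\|_2^2+\frac d{dt}\Big(\frac12\|\nabla w\|_2^2-\langle H,w\rangle\Big)\le C\gamma^2\|\nabla w\|_2^2+C\|H\|_2^2+\|\partial_tH\|_{H^{-1}}\|\nabla w\|_2 .
\]
Since $\|H\|_{L^\infty H^{-1}}\le CN_1(H)$, Gronwall's lemma and \eqref{Ell} give \eqref{E1}. As $\inf\sigma>0$, this yields a solution in $H^1L^2\cap L^2H^2$. The same computation applies to the difference of two such solutions, and gives uniqueness.

\medskip
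{\bf Proof of \eqref{E2}.}
Using now $\|u\cdot\nabla w\|_2\le C\|u\|_6\|\nabla w\|_2^{1/2}\|w\|_{H^2}^{1/2}$ in \eqref{Ell}, we get
\begin{equation}\label{Ell2}
\|w\|_{H^2}\le C\big(\|\sqrt{\widetilde\sigma}\,w_t\|_2+\|\nabla w\|_2+\|H\|_2\big),\qquad w_t=\partial_tw .
\end{equation}
We differentiate the equation in time and test with $w_t$:
\[
\frac12\frac d{dt}\int\widetilde\sigma|w_t|^2+\|\nabla w_t\|_2^2=-\frac12\int m|w_t|^2-\int\sigma(u\cdot\nabla w_t)\cdot w_t-\langle\partial_t(\sigma z),w_t\rangle+\langle\partial_tH,w_t\rangle .
\]
Expand $\partial_t(\sigma z)$ by \eqref{DtSigma}. The terms which are quadratic in $w_t$ are controlled by \eqref{mterm}, by $C\|\sqrt\sigma w_t\|_2^2$, and by
\[
\int\sigma|u||\nabla w_t||w_t|\le C\|u\|_6\|\sqrt\sigma w_t\|_2^{1/2}\|\nabla w_t\|_2^{3/2}.
\]
With $w^\circ=|w|+|\nabla w|$, the other terms coming from $\partial_t(\sigma z)$ are bounded by a constant times
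\[
\int\big(1+|\partial_tu|+|u||\nabla u|+(1+|u|)(1+|m|)\big)\,w^\circ|w_t|+\int(1+|u|)^2\big(|\nabla^2w||w_t|+w^\circ|\nabla w_t|\big).
\]
We apply H\"older's inequality with exponents $(3/2,6,6)$ in the first integral, and $(3,2,6)$ or $(3,6,2)$ in the second. By \eqref{Coef}, the sum is at most $C(1+\|\partial_tu\|_{3/2})\|w\|_{H^2}\|\nabla w_t\|_2$. With \eqref{Ell2}, this gives
\[
\frac d{dt}\|\sqrt{\widetilde\sigma}\,w_t\|_2^2+\|\nabla w_t\|_2^2\le C(1+\|\partial_tu\|_{3/2}^2)\big(\|\sqrt{\widetilde\sigma}\,w_t\|_2^2+\|\nabla w\|_2^2+\|H\|_2^2\big)+C\|\partial_tH\|_{H^{-1}}^2 .
\]
Since $\widetilde\sigma(0)\ge\sigma_*$, the equation gives $\|\sqrt{\widetilde\sigma}\,w_t(0)\|_2\le C(\|w_0\|_{H^2}+\|H(0)\|_2)$. Estimate \eqref{E2} now follows from Gronwall's lemma, \eqref{E1} and \eqref{Ell2}. \qed

\end{document}
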